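# Exotic invertible $K(n)$-local spectra at all large heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the exotic Picard group $\kappa_n$ of the $K(n)$-local category is nonzero at every height $n\ge p-1$, for every prime $p\ge7$. The examples are obtained by applying the $J$-homomorphism to continuous K-theory classes of the Morava stabiliser group, and are detected by profinite Galois descent. The number of independent examples grows faster than any polynomial in $p$, and no finite subgroup detects any of them. The main tool is a family of mod $p$ characteristic classes of Dieudonné modules which are unchanged when the height drops.

## 1. Introduction

A spectrum which is invertible under the smash product is a sphere. Hopkins discovered that this fails after localising at a Morava K-theory, and since [HMS] the group $\mathrm{Pic}_n$ of invertible $K(n)$-local spectra has been a basic object of chromatic homotopy theory. One studies it by sending a spectrum to its Morava E-homology, together with the action of the Morava stabiliser group $\mathbb G_n$. This gives an exact sequence
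$$0\to\kappa_n\to \mathrm{Pic}_n\to \mathrm{Pic}_n^{\mathrm{alg}}.$$
The right-hand term has been computed at all heights and primes by Barthel, Schlank, Stapleton and Weinstein [BSSW]. The kernel $\kappa_n$ is the *exotic* Picard group, and in general it is not even known when it vanishes.

Hopkins, Mahowald and Sadofsky proved that $\kappa_n=0$ if $p-1\nmid n$ and $n^2<2p-1$; Culver and Zhang [CZ] study the boundary case $n^2=2p-1$. In the other direction, $\kappa_n$ has been computed and is nonzero for $(n,p)=(1,2),(2,3),(2,2)$ [HMS, GHMR, BBG+]. It is nonzero at all heights when $p=2$ [HLS], and at height $p-1$ when $p$ is odd [BGHS]; see also [BLL+]. In each of these cases $p-1$ divides $n$, so $\mathbb G_n$ has elements of order $p$, and a finite subgroup detects an exotic class. At the remaining heights $\mathbb G_n$ has no $p$-torsion and this method gives nothing.

Our main theorem produces exotic classes at all large heights. Let $r(p)$ be the number of ways to write $2p-2$ as a sum of distinct odd positive integers, each at most $2p-7$.

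**Theorem A** (Theorem 6.2). *Let $p\ge7$ and $n\ge p-1$. Then $\kappa_n\ne0$. More precisely, $\kappa_n$ has a subgroup which surjects onto $(\mathbb Z/p)^{r(p)}$, and every $X$ in this subgroup satisfies $L_{K(n)}(E_n^{hF}\otimes X)\simeq E_n^{hF}$ for every finite $F\subset\mathbb G_n$.*

We have $r(p)\ge1$, since $2p-2=5+(2p-7)$. The first values are $r(7)=1$, $r(11)=5$ and $r(13)=9$, and $r(p)$ grows faster than any polynomial. We do not determine $\kappa_n$, and our argument does not cover $p=3$ or $5$.

We use profinite Galois descent as in Mor's work on Brauer groups, and our construction resembles that of [Mor2, §4]. There a strict unit, that is, a map of spectra $\mathbb Z\to\mathfrak{gl}_1$, is used to push group cohomology classes into the Picard sheaf of Morava E-theory. The resulting cyclic algebras are permanent cycles by construction, and are detected by a cup product. Here the role of the strict unit is played by the $J$-homomorphism, and that of the finite cyclic group by all of $\mathbb G_n$. A continuous K-theory class of $\mathbb G_n$ with leading term $y\in H^{2p-2}(\mathbb G_n,\mathbb Z_p)$ then gives an exotic spectrum detected by $\alpha_1y$. For representations of finite quotients, this use of $J$ appears in [BBG+, §5]; compare also [BGHS].

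The work lies in showing that $\alpha_1y\ne0$, at heights where the cohomology of $\mathbb G_n$ is not known. Let $\mathbb S_n\subset \mathbb G_n$ be the small stabiliser group. In Section 3 we define classes $x_i\in H^{2i-1}(\mathbb S_n,\overline{\mathbb F}_p)$, and our main computation is the following.

**Theorem B** (Theorem 6.1). *Let $p\ge7$ and $n\ge p-2$. The map*
$$\Lambda[x_1,\dots,x_{p-3}]\to H^{*+1}(\mathbb S_n,\pi_{2p-2}E_n/p),\qquad y\mapsto\alpha_1y,$$
*is injective in degrees $*\le 2p-2$.*

The proof is by induction on the height. It starts at $n=p-2$, the last height accessible to Lazard's theory. There we adapt to twisted coefficients the flag variety method which Dotto and Le Hung [DLH] use to compute $H^*(\mathbb S_n,\mathbb F_{p^n})$.

The inductive step rests on a recent theorem of Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou [BMR+], recalled as Theorem 5.1. It relates consecutive heights by a Gysin sequence. We prove that for $i\ge2$ the class $x_i$ at height $n$ matches the class $x_i$ at height $n-1$; compare the rational statement at height three in [OAI1]. The Euler class interferes exactly once, at $n=p$, where weak chromatic splitting is known to fail [OAI2]. We pass this height by comparing it with height $p-2$.

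### 1.1 Outline of the paper

In Section 2 we construct exotic spectra from K-theory classes and say where they are detected. In Section 3 we define the $x_i$ and lift them to K-theory. Section 4 treats height $p-2$, and Section 5 compares consecutive heights. The two theorems are proved in Section 6.

### 1.2 Notation and conventions

- We fix a prime $p\ge7$ and put $k=\overline{\mathbb F}_p$. Frobenius is denoted $\phi$. Cohomology of profinite groups is continuous.
- $H_n$ is the Honda formal group over $k$. Its automorphism group is $\mathbb S_n=\mathcal O_D^\times$, where $D$ is a division algebra with uniformiser $\varpi$. We write $\det$ for the reduced norm, and $\mathbb G_n=\mathbb S_n\rtimes\mathrm{Gal}(k/\mathbb F_p)$.
- $E_n$ is the Morava E-theory of $(k,H_n)$. We put $A_n=\pi_0E_n/p=k[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mathfrak m$, and $V_n=\pi_{2p-2}E_n/p$.
- $\alpha_1\in H^1(\mathbb G_n,\pi_{2p-2}E_n)$ is the class detecting $\alpha_1\in\pi_{2p-3}S^0$. It is pulled back from the class $[t_1]$ on the moduli stack of formal groups. Its image in $H^1(\mathbb S_n,V_n)$ has the same name.
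- $\ell$ is the $p$-complete connective Adams summand of $ku$.
- For a spectrum $Y$ and a profinite set $S=\lim S_j$, put $C(S,Y)=(\operatorname{colim}Y^{S_j})^\wedge_p$. For a profinite group $G$, put $Y^{BG}=\operatorname{Tot}C(G^\bullet,Y)$ and $Y^t(BG)=\pi_{-t}Y^{BG}$. Thus $Y^{BG}$ is the spectrum of global sections of the $p$-completed constant sheaf $\underline Y$ on the pro-étale site of $BG$. It is lax monoidal in $Y$, and gives continuous cohomology when $Y$ is $H\mathbb Z_p$ or $Hk$.

## 2. The descent spectral sequence

In this section we turn K-theory classes of $\mathbb G_n$ into invertible spectra. We use descent in the following form.

**Theorem 2.1** ([Mor1]; see also [Mor2, §2]). *Morava E-theory defines a sheaf $\mathcal E$ on the pro-étale site of $B\mathbb G_n$, with a hypercomplete Picard sheaf $\mathfrak{pic}(\mathcal E)$ such that $\pi_0\Gamma\,\mathfrak{pic}(\mathcal E)=\mathrm{Pic}_n$. The homotopy sheaves of $\mathfrak{pic}(\mathcal E)$ are $(\pi_0\mathcal E)^\times$ in degree $1$ and $\pi_{t-1}\mathcal E$ in degree $t\ge2$. Their cohomology is the continuous cohomology of $\mathbb G_n$.*

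Put $\mathcal P=\tau_{\ge2}\mathfrak{pic}(\mathcal E)$. This sheaf is $p$-complete, because its homotopy sheaves are.

**Lemma 2.2.** *The map $\pi_0\Gamma\mathcal P\to\mathrm{Pic}_n$ is injective and lands in $\kappa_n$. Moreover, $\Gamma\tau_{\ge2p-1}\mathcal P\simeq\Gamma\mathcal P$.*

*Proof.* Elements of the image vanish in $\pi_0\Gamma\tau_{\le1}\mathfrak{pic}(\mathcal E)$, so their Morava modules are trivial. The kernel is the cokernel of
$$\pi_1\Gamma\,\mathfrak{pic}(\mathcal E)\to H^0(\mathbb G_n,(\pi_0E_n)^\times)=\mathbb Z_p^\times,$$
and this map is onto since $\mathbb Z_p^\times$ consists of units of the $K(n)$-local sphere. Finally, the central subgroup $\mu_{p-1}$ forces $H^*(\mathbb G_n,\pi_tE_n)=0$ for $0<t<2p-2$. ∎

Projection to the bottom homotopy sheaf of $\tau_{\ge2p-1}\mathcal P$ therefore gives a homomorphism
$$\epsilon:\pi_0\Gamma\mathcal P\to H^{2p-1}(\mathbb G_n,\pi_{2p-2}E_n).$$

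**Construction 2.3.** The complex $J$-homomorphism is a map of spectra $ku\to\mathfrak{pic}(S^0)$. Compose it with the unit of $\mathcal E$, pass to $1$-connected covers and $p$-complete. This gives a map of sheaves $\underline{\tau_{\ge2}ku}\to\mathcal P$. Restricting to the summand $\Sigma^{2p-2}\ell$ of $\tau_{\geq 2}ku^\wedge_p$, we obtain a homomorphism
$$\mathcal J:\ell^{2p-2}(B\mathbb G_n)\to\pi_0\Gamma\mathcal P\subset\kappa_n .$$

**Proposition 2.4.** *There is $\nu\in\mathbb F_p^\times$ with the following property. If $Y\in\ell^{2p-2}(B\mathbb G_n)$ has image $y\in H^{2p-2}(\mathbb G_n,\mathbb Z_p)$, then $\epsilon\mathcal J(Y)=\nu\,\alpha_1y$.*

*Proof.* Since $\pi_{2p-2}\mathcal P=0$, the map $\underline{\Sigma^{2p-2}\ell}\to\mathcal P$ factors through $\tau_{\ge2p-1}\mathcal P$. Its composite with the projection to $\Sigma^{2p-1}\pi_{2p-2}\mathcal E$ factors through the $(2p-1)$-truncation of the source, which is $\Sigma^{2p-2}\underline{\mathbb Z}_p$. A map $\underline{\mathbb Z}_p\to\Sigma\pi_{2p-2}\mathcal E$ is a class $a\in H^1(\mathbb G_n,\pi_{2p-2}E_n)$, and it acts on cohomology by cup product with $a$.

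To identify $a$, restrict to the bottom cell of $\Sigma^{2p-2}\ell$. By Adams' computation of the image of $J$, this cell maps to a unit multiple of $\alpha_1$ in $\pi_{2p-2}\Gamma\mathcal P=\pi_{2p-3}L_{K(n)}S^0$. The class $a$ detects this element in filtration one. As sheaves of spaces, $\Omega^{\infty+1}\mathcal P\simeq\Omega^\infty\tau_{\ge1}\mathcal E$, so $a$ is a unit multiple of $\alpha_1$. ∎

## 3. Explicit cocycles

We now construct the classes to which Proposition 2.4 will be applied. They are mod $p$ analogues of the secondary classes of Chern and Simons. We allow semilinear actions, as these are needed in Section 5.

### 3.1 Flagged modules

Let $R$ be $k$, a perfect complete valued field of characteristic $p$, or the valuation ring of such a field. Let a profinite group $G$ act continuously on $R$.

**Definition 3.1.** A *flagged module* is a finite free $W_2(R)$-module $M$ with a continuous semilinear $G$-action, together with a $G$-stable complete flag of direct summands in $M/p$. We write $\mathfrak{gl}=\mathrm{End}_R(M/p)$, and $\mathfrak u\subset\mathfrak{gl}$ for the endomorphisms which strictly lower the flag.

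Choose a basis adapted to the flag. The action is then given by matrices $\rho(\gamma)$ which are upper triangular mod $p$. Let $\sigma(\gamma)$ be the entrywise Teichmüller lift of $\rho(\gamma)\bmod p$, and write
$$\rho=(1+p\beta)\sigma,\qquad\beta\in C^1(G,\mathfrak{gl}).$$
The cocycle identity for $\rho$ gives
$$1+p\,d\beta(\gamma,\gamma')=\sigma(\gamma\gamma')\big(\sigma(\gamma)\cdot\gamma\sigma(\gamma')\big)^{-1}.\tag{3.1}$$
Teichmüller lifts are multiplicative, so the right side is upper triangular with diagonal $1$. Hence $d\beta$ takes values in $\mathfrak u$, and $\operatorname{tr}((d\beta)^i)=0$. For $i\ge1$ we may therefore define
$$x_i(M)=\big[\operatorname{tr}\big(\beta\cup(d\beta)^{i-1}\big)\big]\in H^{2i-1}(G,R).$$

**Lemma 3.2.** *The class $x_i(M)$ is independent of the basis, and natural in $(G,R)$. It is additive for direct sums equipped with the concatenated flag. If $M$ has rank one, it vanishes for $i\ge2$.*

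*Proof.* Consider the lifts of the flag to $M$, equipped with an identification of each graded line with the Teichmüller lift of its reduction. These form a $G$-equivariant torsor under $\mathfrak{gl}/\mathfrak u$. The image $\bar\beta$ of $\beta$ in $C^1(G,\mathfrak{gl}/\mathfrak u)$ is a cocycle for this torsor, so its class does not depend on the basis. Since $\mathfrak u$ and $\mathfrak u\cdot\mathfrak u$ are traceless,
$$x_i(M)=\operatorname{tr}\big([\bar\beta]\cup\delta[\bar\beta]^{\,i-1}\big),\tag{3.2}$$
where $\delta$ is the connecting map of $0\to\mathfrak u\to\mathfrak{gl}\to\mathfrak{gl}/\mathfrak u\to0$. This proves independence and naturality. For a direct sum, $\beta$ is block diagonal. In rank one, $\mathfrak u=0$. ∎

**Example 3.3.** Let $M_n$ be the covariant Dieudonné module of $H_n$. It is free of rank $n$ over $W(k)$, with a semilinear action of $\mathbb G_n$ which is linear on $\mathbb S_n$. The element $1+\varpi$ acts on $M_n/p$ as a regular unipotent, so the lattices $\varpi^jM_n$ give the unique $\mathbb S_n$-stable complete flag. We put
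$$x_i=x_i^{(n)}=x_i(M_n/p^2)\in H^{2i-1}(\mathbb S_n,k).$$
Taking determinants in $\rho=(1+p\beta)\sigma$ shows that $x_1$ is the pullback along $\det$ of a generator $\zeta\in H^1(\mathbb Z_p^\times,\mathbb F_p)$.

### 3.2 Lifting to K-theory

**Proposition 3.4.** *For $1\le i\le p-2$ there are $X_i\in\ell^{2i-1}(B\mathbb G_n)$ and $\nu_i\in k$ such that $x_i=\nu_i\xi_i$, where $\xi_i$ is the image of $X_i$ in $H^{2i-1}(\mathbb S_n,\mathbb F_p)$.*

For a perfect $\mathbb F_p$-algebra $R$, put $T(R)=TC(W(R))^\wedge_p$. The functor $TC/p$ commutes with filtered colimits of rings [CMM] and with finite products, and is insensitive to $p$-completion. Hence $T(C(S,R))=C(S,T(R))$ for $R$ discrete and $S$ profinite.

Suppose $G$ acts continuously on $k$, and semilinearly on a finite free $W(k)$-module $M$. The action is a descent datum over the cosimplicial ring $W(C(G^\bullet,k))$. The cyclotomic trace then gives a class
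$$[M]\in\pi_0\operatorname{Tot}T(C(G^\bullet,k)).$$
This class is defined more generally for equivariant perfect complexes, and is additive in cofibre sequences. When $G$ acts trivially on $k$, it lies in $T(k)^0(BG)$.

**Lemma 3.5.** *For $2\le i\le p-2$ there is a map of spectra $\tilde x_i:T(k)\to\Sigma^{2i-1}Hk$ which sends $[M_n]\in T(k)^0(B\mathbb S_n)$ to $x_i$.*

*Proof.* The groups $GL_m(k)$, their upper triangular subgroups, and products of these have no cohomology with coefficients in $k$ in positive degrees [Qui, §11].

Define $\sigma$ and $\beta$ on the discrete group $GL_m(W_2(k))$ by the same formulas as above. By (3.1), $d\beta$ is inflated from a cocycle on $GL_m(k)$. So $\operatorname{tr}((d\beta)^i)=d\eta$ for a cochain $\eta$ on $GL_m(k)$, unique up to a coboundary. Put
$$\tilde x_i=[\operatorname{tr}(\beta\cup(d\beta)^{i-1})-\eta]\in H^{2i-1}(GL_m(W_2(k)),k).$$
On upper triangular matrices $\eta$ is a cocycle, hence a coboundary. Thus $\tilde x_i$ pulls back to $x_i$ on $\mathbb S_n$ when $m=n$. By uniqueness of $\eta$, the classes $\tilde x_i$ are additive under block sum. They therefore define a primitive class on
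$$BGL(W_2(k))^+=\Omega^\infty Y,\qquad Y=\tau_{\ge1}K(W_2(k)).$$

This class has degree at most $2p-5$. The truncation $\tau_{\le 2p-5}Y_{(p)}$ is a sum of Eilenberg–Mac Lane spectra. By Cartan's computation [Car], in our range of degrees the indecomposables of $H_*(K(\pi,j),\mathbb F_p)$ are $\pi/p$ in degree $j$ and $\pi[p]$ in degree $j+1$, and these inject into stable homology. So the primitive class $\tilde x_i$ comes from a map $Y\to\Sigma^{2i-1}Hk$. This map extends over $K(W_2(k))$, because $H^{2i}(H\mathbb Z,k)=0$ for $0<2i<2p-2$.

Finally, $K(W_2(k))\to TC(W_2(k))$ is a $p$-adic equivalence, by [HM] and because $k$ is algebraically closed. We precompose with $T(k)\to TC(W_2(k))^\wedge_p$. The image of $[M_n]$ there is the class of the representation $M_n/p^2$ of a finite quotient of $\mathbb S_n$, on which $\tilde x_i$ takes the value $x_i$. ∎

The next lemma plays the role of a reduced trace; compare [HLL]. An ordinary transfer would lose a factor of $n$, which may be divisible by $p$.

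**Lemma 3.6.** *There is a class $\tau\in T(\mathbb F_p)^0(B\mathbb G_n)$ whose image in $T(k)^0(B\mathbb S_n)$ is $[M_n]$.*

*Proof.* Let $R^\bullet=C(\mathbb G_n^\bullet,k)$ and $R_0^\bullet=C(\mathbb G_n^\bullet,\mathbb F_p)$. There is an exact sequence
$$0\to R_0^\bullet\to R^\bullet\xrightarrow{\phi-1}R^\bullet\to0.$$
These rings are ind-étale over $\mathbb F_p$, and for such $R$ we have $THH_*(W(R);\mathbb F_p)=R\otimes THH_*(\mathbb Z;\mathbb F_p)$. So $THH(W(R_0^s))$ is $p$-adically the fibre of $\phi-1$ on $THH(W(R^s))$. Applying $TC$ and totalising gives a fibre sequence
$$T(\mathbb F_p)^{B\mathbb G_n}\to\operatorname{Tot}T(R^\bullet)\xrightarrow{\phi-1}\operatorname{Tot}T(R^\bullet).$$
It remains to show that $[\phi^*M_n]=[M_n]$. Verschiebung embeds $M_n$ equivariantly in $\phi^*M_n$, with cokernel a one-dimensional $k$-vector space. This line is the cokernel of $p$ on its Teichmüller lift, so its class is zero. ∎

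*Proof (Proposition 3.4).* The class $x_1$ is pulled back along a homomorphism $\mathbb G_n\to\mathbb Z_p$. It lifts to $\ell$-cohomology because $\mathbb Z_p$ has cohomological dimension one.

Let $i\ge2$. By the theorem of Bökstedt and Madsen, in the form given in [BM, §2],
$$T(\mathbb F_p)\simeq j\oplus\Sigma j\oplus\Sigma^{-1}\ell\oplus\Sigma^3\ell\oplus\Sigma^5\ell\oplus\dots\oplus\Sigma^{2p-5}\ell\oplus\Sigma^{2p-1}\ell,$$
where $j$ is the connective cover of the $K(1)$-local sphere. Hence $H^{2i-1}(T(\mathbb F_p),k)$ is spanned by the bottom class of the summand $\Sigma^{2i-1}\ell$. The restriction of $\tilde x_i$ to $T(\mathbb F_p)$ is some multiple $\nu_i$ of this class. Take $X_i$ to be the component of $\tau$ in that summand. ∎

## 4. The case $n=p-2$

Throughout this section $n=p-2$. Our aim is to start the induction.

**Proposition 4.1.** *The map $\Lambda[x_1,\dots,x_{n-1}]\to H^{*+1}(\mathbb S_n,V_n)$ given by $y\mapsto\alpha_1y$ is injective.*

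Let $\mathsf G=GL_n$ over $k$, with upper triangular subgroup $\mathsf B=\mathsf T\mathsf U$. Write $\mathfrak{gl},\mathfrak b,\mathfrak t,\mathfrak u$ for the Lie algebras and $e_{ab}$ for the matrix units.

Choose a basis of $M_n$ adapted to the flag and consisting of eigenvectors for $\mathbb F_{p^n}^\times\subset\mathbb S_n$. Then $z\in\mathbb F_{p^n}^\times$ acts mod $p$ by a diagonal matrix with entries $z,z^p,\dots,z^{p^{n-1}}$ in some order. The ring $\mathcal O_D\otimes W(k)$ consists of the matrices which are upper triangular mod $p$. The ideal $\mathfrak r$ generated by $\varpi$ consists of those which are strictly upper triangular mod $p$. The Lie algebra which approximates $\mathbb S_n$ is
$$\mathfrak l=\mathfrak r/p\mathfrak r=\mathfrak u\ltimes\mathfrak{gl}/\mathfrak u .$$
This description, and the use of the flag variety below, follow [DLH].

### 4.1 The Lie algebra

The trace form identifies $(\mathfrak{gl}/\mathfrak u)^*$ with $\mathfrak b$. So the Chevalley–Eilenberg complex of $\mathfrak l$ is $C=\Lambda\mathfrak u^*\otimes\Lambda\mathfrak b$, the complex computing $H^*(\mathfrak u,\Lambda\mathfrak b)$. It contains the subcomplex $C'=\Lambda\mathfrak u^*\otimes\Lambda\mathfrak u$, and
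$$C=C'\otimes\Lambda[t_1,\dots,t_n],\qquad t_a=e_{aa},\qquad c_a:=-dt_a\in C'.$$

We will use three kinds of cocycle. The first two are
$$h=e_{1n}\in\mathfrak b,\qquad g=\sum_{b=1}^n e_{1b}\wedge e_{bn}\in\Lambda^2\mathfrak b .$$
Both are $\mathsf U$-invariant, since $g$ is the image of $h$ under the $\mathsf G$-map $\mathfrak{gl}\to\Lambda^2\mathfrak{gl}$ dual to the bracket. Note that
$$g=(t_1-t_n)h+g'\qquad\text{with }g'\in C'.\tag{4.1}$$

For the third kind, let $\mathfrak l$ act on $\mathfrak{gl}$ through $\mathfrak u$. Let $\beta\in C^1(\mathfrak l,\mathfrak{gl})$ be the lower triangular lift of the projection $\mathfrak l\to\mathfrak{gl}/\mathfrak u$. This projection is a cocycle, so $\Theta=d\beta$ takes values in $\mathfrak u$. Put $\bar x_i=\operatorname{tr}(\beta\Theta^{i-1})$.

Let $\lambda$ be the character $\operatorname{diag}(z_a)\mapsto z_n/z_1$ of $\mathsf T$. Write $C_\lambda=(C\otimes\lambda)^{\mathsf T}$, and similarly $C'_\lambda$. Then $h$ and $g$ lie in $C_\lambda$, while $t_a$, $c_a$ and $\bar x_i$ are $\mathsf T$-invariant.

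**Lemma 4.2.** *A weight of $C\otimes\lambda$ is zero if it is divisible by $p$, or if it is trivial on $\mathbb F_{p^n}^\times$.*

*Proof.* Each root occurs once in $\mathfrak l$, so the coordinates $\mu_a$ of such a weight satisfy $|\mu_a|\le n=p-2$. This gives the first claim. For the second, reorder the coordinates so that $\sum\mu_ap^{a-1}\equiv0\bmod p^n-1$. The sum has absolute value less than $p^n-1$, so it is zero. Its lowest nonzero digit would be divisible by $p$, so all $\mu_a$ vanish. ∎

**Lemma 4.3.** *The $k[c_1,\dots,c_n]$-module $\mathcal H=H^*(C'_\lambda)$ is generated by $h$, and has dimension $(n-1)!$ over $k$.*

*Proof.* Let $Z=\Lambda^j\mathfrak u\otimes\lambda$. We first claim that differentiation gives an isomorphism
$$H^*(\mathsf B,Z)=H^*(\mathsf U,Z)^{\mathsf T}\to H^*(\mathfrak u,Z)^{\mathsf T}.$$
Filter the cobar complex of $\mathsf U$ by powers of the augmentation ideal; the filtration is finite in each weight. The $E_1$-page is the tensor product of $Z$ with the cohomology of the vector group $\mathfrak u$. This is $Z\otimes\Lambda\mathfrak u^*$, tensored with exterior and symmetric algebras on Frobenius twists of $\mathfrak u^*$. A nonconstant monomial in the twisted factors has nonzero weight divisible by $p$. By Lemma 4.2 it cannot contribute in weight zero. So differentiation is an isomorphism on $E_1$-pages in weight zero, which proves the claim.

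On the variety $\mathrm{Fl}=\mathsf G/\mathsf B$ of flags $\mathcal V_\bullet$, the module $Z$ gives the bundle $\Omega^j\otimes\mathcal L$, where $\mathcal L=\mathrm{Hom}(\mathcal V_1,\mathcal V_n/\mathcal V_{n-1})$. The sequence $0\to\mathfrak u\to\mathfrak b\to\mathfrak t\to0$ gives the Atiyah extension. Hence, up to sign, $c_a$ acts as the Hodge Chern class of $\mathcal V_a/\mathcal V_{a-1}$.

Consider the projections $\mathrm{Fl}\to X\xrightarrow{\pi}\mathbb P^{n-1}$, where $X$ parametrises pairs $\mathcal V_1\subset\mathcal V_{n-1}$. By the projective bundle formula, $H^*(\mathrm{Fl},\Omega^*\otimes\mathcal L)$ is a sum of $(n-2)!$ copies of $H^*(X,\Omega^*\otimes\mathcal L)$, indexed by monomials in $c_2,\dots,c_{n-1}$.

The fibres of $\pi$ are projective spaces on which $\mathcal L$ has degree one. On a projective space, $\Omega^j(1)$ is acyclic for $j>0$. Moreover $R\pi_*\mathcal L$ is the tangent bundle $\mathcal T$. Hence
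$$H^*(X,\Omega^j\otimes\mathcal L)=H^*(\mathbb P^{n-1},\Omega^j\otimes\mathcal T).$$
For $j=0$ this is $\mathfrak{gl}/k$, in degree zero. For $j>0$ the Euler sequence identifies it with $H^{*+1}(\mathbb P^{n-1},\Omega^j)$. So for $1\le j\le n-1$ it is a trivial $\mathsf G$-module of dimension one, spanned by $c_1^{j-1}\cdot\mathrm{id}_{\mathcal T}$. In particular $h$ is a nonzero multiple of $\mathrm{id}_{\mathcal T}$.

Now $H^*(\mathsf G,k)=k$ and $H^*(\mathsf G,\mathfrak{gl})=k$ by [Jan, II.4.13]. Since $p\nmid n$, it follows that $H^*(\mathsf G,\mathfrak{gl}/k)=0$. The spectral sequence
$$H^*(\mathsf G,H^*(\mathrm{Fl},\Omega^j\otimes\mathcal L))\Rightarrow H^*(\mathsf B,Z)$$
therefore identifies $\mathcal H$ with the $\mathsf G$-invariants of $H^*(\mathrm{Fl},\Omega^*\otimes\mathcal L)$. These have a basis of $(n-1)\cdot(n-2)!$ elements, each a monomial in the $c_a$ times $h$. ∎

**Lemma 4.4.** *The cocycle $\bar x_i$ is cohomologous to $\eta_i+\sum_ac_a^{i-1}t_a$, where $\eta_i\in C'$ is $\mathsf T$-invariant and $d\eta_i=\sum_ac_a^i$.*

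*Proof.* Write $\beta=\beta'+t$, with $\beta'$ strictly lower triangular and $t=\operatorname{diag}(t_a)$. Both $\beta'$ and $\Theta'=d\beta'$ have entries in $C'$. The matrix $\Theta'=\Theta-dt$ is upper triangular with diagonal $(c_a)$. So $\eta_i=\operatorname{tr}(\beta'\Theta'^{\,i-1})$ satisfies $d\eta_i=\sum c_a^i$.

Put $\varepsilon=\sum_{j=0}^{i-2}\Theta'^{\,j}\,t\,\Theta^{i-2-j}$. Then $d\varepsilon=\Theta^{i-1}-\Theta'^{\,i-1}$, and hence
$$\beta\Theta^{i-1}=\beta'\Theta'^{\,i-1}+\sum_{j=0}^{i-1}\Theta'^{\,j}\,t\,\Theta^{i-1-j}-d(\beta'\varepsilon).$$
In the sum all factors are upper triangular, and $\Theta$ is strictly so. Only the term $j=i-1$ has nonzero trace, and its trace is $\sum c_a^{i-1}t_a$. ∎

For a set $I$ of indices, write $\bar x_I=\prod_{i\in I}\bar x_i$, and similarly for other classes.

**Proposition 4.5.** *The classes $h\bar x_I$ and $g\bar x_I$, for $I\subset\{1,\dots,n-1\}$, form a basis of $H^*(C_\lambda)$.*

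*Proof.* Put $\psi_0=c_1-c_n$, and $\psi_i=\sum_ac_a^i$ for $1\le i\le n-1$. These annihilate $\mathcal H$: for $\psi_0$ differentiate (4.1), and for the others use Lemma 4.4.

At a common zero of $\psi_1,\dots,\psi_{n-1}$, Newton's identities give $\prod(z-c_a)=z^n-b$ for some $b$. If also $c_1=c_n$, this polynomial has a repeated root, so $b=0$. Thus $\psi_0,\dots,\psi_{n-1}$ is a regular sequence, and $k[c]/(\psi)$ has dimension $(n-1)!$. By Lemma 4.3,
$$\mathcal H\cong k[c]/(\psi)\cdot h .$$

Filter $C_\lambda$ by the number of factors $t_a$. The $E_1$-page is the Koszul complex $\mathcal H\otimes\Lambda[t_1,\dots,t_n]$. The Koszul homology of a complete intersection is an exterior algebra [Tat]. Here its generators are $z_0=t_1-t_n$ and $z_i=\sum c_a^{i-1}t_a$ for $1\le i\le n-1$. So $E_2$ has basis $hz_I$ and $hz_0z_I$, for $I\subset\{1,\dots,n-1\}$. By (4.1) and Lemma 4.4, these are, up to sign, the leading terms of cocycles representing $h\bar x_I$ and $g\bar x_I$. The spectral sequence therefore degenerates, and the claim follows. ∎

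### 4.2 The group

Let $P=1+\varpi\mathcal O_D$, and let $v$ be the valuation on $D$ with $v(p)=1$. Since $1/n>1/(p-1)$, the function $\omega(\gamma)=v(\gamma-1)$ is a $p$-valuation on $P$. Filter $k[[P]]$ by placing $\gamma-1$ in filtration $\omega(\gamma)$. By Lazard's theorem, the associated graded algebra is the enveloping algebra of $\mathfrak l$. The dual increasing filtration on cochains gives a convergent multiplicative spectral sequence
$$E_1=H^*(\mathfrak l,k)\Rightarrow H^*(P,k);\tag{4.2}$$
see [Laz, III.2.3] and [Sør]. It is $\mathbb F_{p^n}^\times$-equivariant, and its differentials strictly lower the filtration.

*Proof (Proposition 4.1).* We first show that $\bar x_i$ is a permanent cycle, with $x_i$ a representative. Give $e_{ab}$ degree $(b-a)/n$. Then $0\to\mathfrak u\to\mathfrak{gl}\to\mathfrak{gl}/\mathfrak u\to0$ is a strict exact sequence of filtered $k[[P]]$-modules. Its associated graded is the sequence of $\mathfrak l$-modules with the same names. For $\gamma\in P$, the element $\bar\beta(\gamma)$ has filtration at least $\omega(\gamma)-1$, and its leading term is the projection to $\mathfrak{gl}/\mathfrak u$ of the symbol of $\gamma$. So $\bar\beta$ is a cocycle of filtration $1$, with leading term the projection $\mathfrak l\to\mathfrak{gl}/\mathfrak u$. Connecting maps and cup products are compatible with passing to leading terms. By (3.2), $x_i$ is represented in filtration $i$ with leading term $\bar x_i$.

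Next, $h$ is a permanent cycle. It comes from the homomorphism $P\to k$ given by the $(n,1)$ entry of $\rho/p$, which we also call $h$.

By Lemma 4.2, the part of (4.2) on which $\mathbb F_{p^n}^\times$ acts as it does on $h$ has $E_1=H^*(C_\lambda)$. By Proposition 4.5, the only possible target of a differential on $g$ is $g\bar x_1$. This has higher filtration than $g$, so $g$ is a permanent cycle too. Thus this part of the spectral sequence degenerates, and the classes $hx_I$ are linearly independent in $H^*(P,k)$.

Finally, reduce $\alpha_1$ modulo $\mathfrak m$ and restrict it to $P$. The result is the function $t_1$, which is a nonzero multiple of a Frobenius twist of $1+z\varpi+\cdots\mapsto z\bmod p$. The same description holds for $h$. So some power of Frobenius on the coefficients takes $h$ to a unit multiple of $\alpha_1$. By Proposition 3.4, Frobenius takes each $x_i$ to a unit multiple of itself. Hence the classes $\alpha_1x_I$ are linearly independent. ∎

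## 5. Changing the height

In this section we compare height $n$ with height $n-1$. We first recall the input from [BMR+], and then show that $x_i$ and $\alpha_1$ are compatible with it.

### 5.1 The Gysin sequence

Let $\mathbb H_n$ be the universal $p$-divisible group over $A_n$. Let $K=k((u_{n-1}))$ be the residue field of $A_n$ at $(u_1,\dots,u_{n-2})$. Over $K$, the identity component of $\mathbb H_n$ has height $n-1$. Its isomorphisms with $H_{n-1}$ are classified by a Galois extension $L/K$ with group $\mathbb S_{n-1}$, studied by Gross and Torii. The completion $\widehat L$ is isomorphic to $k((t^{1/p^\infty}))$, and
$$\Pi=\mathbb S_n\times\mathbb S_{n-1}$$
acts continuously on it [BMR+, §1.2]. Since $\widehat L$ is perfect, there is a $\Pi$-equivariant splitting
$$\mathbb H_{n,\widehat L}\cong H_{n-1,\widehat L}\oplus H^{\text{ét}},\tag{5.1}$$
where $H^{\text{ét}}$ is étale of height one. Put
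$$N=\ker(\det:\mathbb S_n\to\mathbb Z_p^\times),\qquad Q=\Pi/N=\mathbb Z_p^\times\times\mathbb S_{n-1}.$$

**Theorem 5.1** ([BMR+, §1.2]). *Let $n\ge2$. Then $H^s(N,\widehat L)$ is $k$ for $s=0$, is one-dimensional over $k$ for $s=n$, and vanishes otherwise. The group $\mathbb Z_p^\times$ acts on $H^n(N,\widehat L)$ through $a\mapsto a^{n-1}\bmod p$.*

Let $\chi$ be the character by which $Q$ acts on $H^n(N,\widehat L)$.

**Lemma 5.2.** *There is a class $\mathrm{eu}\in H^{n+1}(Q,\chi^{-1})$ such that, for every finite-dimensional continuous $k$-representation $U$ of $Q$, there is a long exact sequence*
$$\cdots\to H^{s-n-1}(Q,U\otimes\chi)\xrightarrow{\ \mathrm{eu}\ }H^s(Q,U)\to H^s(\Pi,U\otimes\widehat L)\to H^{s-n}(Q,U\otimes\chi)\to\cdots$$
*The same holds for closed subgroups of $Q$ and their preimages in $\Pi$. Moreover, if $\mathfrak n\subset\widehat L$ is the maximal ideal of the valuation ring, then $H^*(\Pi,\mathfrak n)\to H^*(\Pi,\widehat L)$ is zero.*

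*Proof.* Continuous cochains with values in $\widehat L$ form Polish groups, since $k$ is countable. A continuous homomorphism of Polish groups whose image has countable index is open, by Pettis' theorem [Kec, §9]. So whenever a cohomology group with coefficients in $\widehat L$ is countable, the differential is an open map onto an open subgroup of the cocycles. As the groups are complete and ultrametric, it then has a continuous section over its image.

By Theorem 5.1 this applies to $N$ in every degree. Hence the groups $H^*(N,\widehat L)$ are discrete, and the Hochschild–Serre spectral sequence exists. It has two rows, and by multiplicativity its differential is cup product with a class $\mathrm{eu}$. This gives the exact sequence.

Compact $p$-adic Lie groups have finite-dimensional cohomology in each degree, so $H^s(\Pi,\widehat L)$ is countable. The coboundaries are therefore open for $\Pi$ as well. If a cocycle $c$ takes values in $\mathfrak n$, then $\phi^jc\to0$ uniformly, so $\phi^jc$ is a coboundary for large $j$. Since $\phi$ is an automorphism of $\widehat L$, the cocycle $c$ is a coboundary. ∎

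**Lemma 5.3.** *If $n=p$, the restriction of $\chi$ to $\mathbb S_{p-1}$ is a nontrivial power of $\det\bmod p$.*

*Proof.* Frobenius acts on $H^p(N,\widehat L)$ bijectively, semilinearly and equivariantly, so $\chi^p=\chi$. Any continuous character $\mathbb S_{p-1}\to\mathbb F_p^\times$ factors through $\mathbb F_{p^{p-1}}^\times$, and is therefore a power of $\det\bmod p$.

The group $\mathbb S_{p-1}$ contains a cyclic group $C_p$, which acts faithfully on $\widehat L$. The normal basis theorem gives $H^*(N\times C_p,\widehat L)=H^*(N,\widehat L^{C_p})$. This vanishes in large degrees, since $N\subset\mathbb S_p$ has no $p$-torsion. By Lemma 5.2, $\mathrm{eu}$ restricts nontrivially to $H^{p+1}(C_p,k)$.

Every automorphism $a\in\mathbb F_p^\times$ of $C_p$ is induced by conjugation in $\mathbb S_{p-1}$. Indeed, Skolem–Noether provides an element of the division algebra, and we may multiply it by a power of the uniformiser $\zeta_p-1$ to make it a unit. This automorphism acts on $H^{p+1}(C_p,k)$ by $a^{\pm(p+1)/2}$, which is not always $1$ since $p>3$. So the restriction of $\mathrm{eu}$ is not invariant under the normaliser of $C_p$, and $\chi$ must be nontrivial on $\mathbb S_{p-1}$. ∎

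### 5.2 Comparison of classes

**Proposition 5.4.** *For $i\ge2$, the classes $x_i^{(n)}$ and $x_i^{(n-1)}$ have the same image in $H^{2i-1}(\Pi,\widehat L)$.*

*Proof.* Let $\mathcal O=k\oplus\mathfrak n$ be the valuation ring of $\widehat L$. Pull $\mathbb H_n$ back along $A_n\to k[[u_{n-1}]]\to\mathcal O$. Let $M$ be the Dieudonné module of the result modulo $p^2$, a free $W_2(\mathcal O)$-module [BBM].

The action of $\mathbb S_n$ on $\mathbb H_n$ is an isomorphism between two pullbacks of $\mathbb H_n$ to $C(\mathbb S_n,A_n)$. Base change to the perfect ring $C(\Pi,\mathcal O)$ shows that the semilinear action of $\Pi$ on $M$ is continuous.

By (5.1), $M$ becomes over $\widehat L$ the sum of the base change of $M_{n-1}/p^2$ and a module of rank one. Give this sum the concatenated flag. Intersecting with $M/p$ gives a $\Pi$-stable flag of saturated submodules, which are direct summands because $\mathcal O$ is a valuation ring. So $M$ is a flagged module over $\mathcal O$, and we have a class
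$$x_i(M)\in H^{2i-1}(\Pi,\mathcal O)=H^{2i-1}(\Pi,k)\oplus H^{2i-1}(\Pi,\mathfrak n).$$

Over the residue field, $M$ becomes $M_n/p^2$ with its unique stable flag. Hence the first component of $x_i(M)$ is $x_i^{(n)}$. The second component vanishes in $H^{2i-1}(\Pi,\widehat L)$ by Lemma 5.2. On the other hand, Lemma 3.2 shows that the image of $x_i(M)$ in $H^{2i-1}(\Pi,\widehat L)$ is that of $x_i^{(n-1)}$. ∎

The next result is an algebraic form of a map of ring spectra constructed in [BMR+]. We give a direct proof.

**Proposition 5.5.** *For each $r\ge1$ there is a continuous $\Pi$-equivariant $k$-linear map $V_n\to(V_{n-1}/\mathfrak m^r)\otimes\widehat L$. The induced map*
$$\Phi_r:H^*(\mathbb S_n,V_n)\to H^*(\Pi,(V_{n-1}/\mathfrak m^r)\otimes\widehat L)$$
*sends $\alpha_1$ to the image of $\alpha_1\in H^1(\mathbb S_{n-1},V_{n-1})$.*

*Proof.* Let $R=(A_{n-1}/\mathfrak m^r)\otimes_k\widehat L$, a nilpotent thickening of $\widehat L$. By (5.1), the $p$-divisible group $H'=\mathbb H_{n-1,R}\oplus H^{\text{ét}}_R$ is a $\Pi$-equivariant deformation of $\mathbb H_{n,\widehat L}$. We claim there is a unique pair consisting of a ring map $f:A_n\to R$ lifting $A_n\to\widehat L$, and an isomorphism of deformations $f^*\mathbb H_n\cong H'$.

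It is enough to treat a square-zero extension, with kernel $I$. The ring $A_n$ has the $p$-basis $u_1,\dots,u_{n-1}$. So lifts of a ring map exist, and form a torsor under $\mathrm{Hom}(\Omega_{A_n/\mathbb F_p},I)$. Deformations of the $p$-divisible group have no automorphisms, and form a torsor under $\mathrm{Lie}\,\mathbb H_n\otimes\mathrm{Lie}\,\mathbb H_n^\vee\otimes I$ [Ill, §4]. These torsors are compared by the Kodaira–Spencer map. It is an isomorphism at the closed point of $A_n$ by universality, and hence everywhere. This proves the claim.

By uniqueness, the pair is $\Pi$-equivariant. If $p^j\ge r$, then $f(a^{p^j})$ is the $p^j$th power of the image of $a$ in $\widehat L$. This shows that $f$ is $k$-linear. It also shows that $f$ is continuous, as $A_n$ is a finite free module over $A_n^{p^j}$.

Passing to formal groups, we obtain an equivariant isomorphism between the pullbacks to $R$ of the universal formal groups of heights $n$ and $n-1$. Both $V_n$ and $V_{n-1}$ are the $(p-1)$st power of the module of invariant differentials. In both cases $\alpha_1$ is pulled back from the moduli stack of formal groups. The proposition follows. ∎

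## 6. Bounding $\kappa_n$ from below

We can now prove the two theorems of the introduction.

**Theorem 6.1.** *Let $n\ge p-2$, and let $y\in\Lambda[x_1,\dots,x_{p-3}]$ be nonzero and homogeneous of degree at most $2p-2$. Then $\alpha_1y\ne0$ in $H^*(\mathbb S_n,V_n)$.*

*Proof.* We induct on $n$, the case $n=p-2$ being Proposition 4.1. Let $n\ge p-1$, and let $s\le2p-1$ be the degree of $\alpha_1y$. Write $y=y'+x_1y''$, with $y',y''\in\Lambda[x_2,\dots,x_{p-3}]$. Using the classes $x_i^{(n-1)}$, form
$$w=\alpha_1(y'+\zeta y'')\in H^*(Q,V_{n-1})=H^*(\mathbb S_{n-1},V_{n-1})\otimes\Lambda[\zeta].$$
By the inductive hypothesis, $w\ne0$.

The groups $H^*(Q,V_{n-1}/\mathfrak m^r)$ are finite-dimensional in each degree, so their limit over $r$ is $H^*(Q,V_{n-1})$. Hence the reduction $w_r$ of $w$ is nonzero for large $r$. By Example 3.3 and Propositions 5.4 and 5.5, $\Phi_r(\alpha_1y)$ is the image of $w_r$. By Lemma 5.2, this image vanishes only if $w_r$ lies in
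$$\mathrm{eu}\cdot H^{s-n-1}(Q,V_{n-1}/\mathfrak m^r\otimes\chi).\tag{6.1}$$
There are three cases.

*Case 1: $p-1\nmid n-1$.* The central subgroup $\mu_{p-1}\subset\mathbb Z_p^\times$ of $Q$ acts trivially on $V_{n-1}$, and nontrivially on $\chi$ by Theorem 5.1. So (6.1) is zero, and $\Phi_r(\alpha_1y)\ne0$ for large $r$.

*Case 2: $p-1\mid n-1$ and $n\ne p$.* Then $n\ge2p-1$, so $s-n-1<0$ and (6.1) is again zero.

*Case 3: $n=p$.* Suppose that $\alpha_1y=0$. Then for every $r$ the solutions of $\mathrm{eu}\cdot z_r=w_r$ form a nonempty finite-dimensional affine space. An inverse limit of such spaces is nonempty, so
$$w=\mathrm{eu}\cdot z\qquad\text{for some }z\in H^{s-p-1}(\mathbb Z_p^\times\times\mathbb S_{p-1},V_{p-1}\otimes\chi).$$

We now lower the height once more. Let $\Pi'$, $\widehat L'$ and $\Phi'_r$ be the objects of Section 5 at height $p-1$. For $\theta\in\{1,\chi\}$, Proposition 5.5 gives maps
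$$\Psi_r:H^*(\mathbb Z_p^\times\times\mathbb S_{p-1},V_{p-1}\otimes\theta)\to H^*(\mathbb Z_p^\times\times\Pi',\,V_{p-2}/\mathfrak m^r\otimes\widehat L'\otimes\theta),$$
which commute with multiplication by $\mathrm{eu}$.

Take $\theta=\chi$. By Lemma 5.3, it factors through the determinant of $\mathbb S_{p-1}$. So by Lemma 5.2, in degrees less than $p-1$ the target of $\Psi_r$ is
$$H^*(\mathbb Z_p^\times\times\det(\mathbb S_{p-1})\times\mathbb S_{p-2},\,V_{p-2}/\mathfrak m^r\otimes\chi).$$
This vanishes, since $\mu_{p-1}\subset\det(\mathbb S_{p-1})$ acts by a nontrivial character, again by Lemma 5.3. The degree of $z$ is $s-p-1\le p-2$. Hence $\Psi_r(z)=0$, and so $\Psi_r(w)=0$ for every $r$.

But $\Psi_r(w)=\Phi'_r(\alpha_1y')\pm\zeta\,\Phi'_r(\alpha_1y'')$. Height $p-1$ falls under Case 1, so this is nonzero for large $r$. This is a contradiction. ∎

**Theorem 6.2.** *Let $n\ge p-1$. Then $\kappa_n$ has a subgroup which surjects onto $(\mathbb Z/p)^{r(p)}$, and whose elements become trivial over $E_n^{hF}$ for every finite $F\subset\mathbb G_n$.*

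*Proof.* There are $r(p)$ subsets $I\subset\{1,\dots,p-3\}$ with $\sum_{i\in I}(2i-1)=2p-2$. For each of them, form the product $X_I\in\ell^{2p-2}(B\mathbb G_n)$ of the classes in Proposition 3.4. Let $\kappa'\subset\pi_0\Gamma\mathcal P\subset\kappa_n$ be the subgroup generated by the elements $\mathcal J(X_I)$.

By Theorem 6.1 we have $x_i\ne0$ for $i\le p-3$, so $\nu_i\ne0$. By Proposition 2.4, the composite
$$\kappa'\xrightarrow{\ \epsilon\ }H^{2p-1}(\mathbb G_n,\pi_{2p-2}E_n)\to H^{2p-1}(\mathbb S_n,V_n)$$
sends $\mathcal J(X_I)$ to a nonzero multiple of $\alpha_1x_I$. These classes are linearly independent by Theorem 6.1. So the image of $\kappa'$ is $(\mathbb Z/p)^{r(p)}$.

Let $F$ be finite. Construction 2.3 is a map of sheaves, so the image of $\mathcal J(X_I)$ in $\pi_0\mathfrak{pic}(E_n)^{hF}$ depends only on the image of $X_I$ in $(\tau_{\ge2}ku)^0(BF)\subset (KU^\wedge_p)^0(BF)$. This image is a product of classes of odd degree and a power of the Bott element. The K-theory of $BF$ vanishes in odd degrees [Ati], so the image is zero. Thus $E_n\otimes X\simeq E_n$ as $F$-equivariant $K(n)$-local $E_n$-modules for every $X\in\kappa'$. Since $X$ is dualisable, taking homotopy fixed points gives $L_{K(n)}(E_n^{hF}\otimes X)\simeq E_n^{hF}$. ∎

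**Remark 6.3.** The hypothesis $p\ge7$ enters through the start of the induction. For $p=3$ and $p=5$, the algebra $\Lambda[x_1,\dots,x_{p-3}]$ vanishes in degree $2p-2$.
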